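# Affine Deligne–Lusztig varieties in the shrunken Weyl chambers

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every element $x$ of a shrunken Weyl chamber and every $\sigma$-conjugacy class $[b]$ of a quasi-split group, we determine whether $X_x(b)$ is empty, its dimension, and the number of orbits of its top dimensional irreducible components. The first two answers are given by paths in the double Bruhat graph. The third is given by sections of line bundles on Lusztig varieties of the dual group. In particular, we prove both conjectures of Schremmer on the double Bruhat graph.

## 1. Introduction

Let $G$ be a quasi-split reductive group over a non-archimedean local field $F$. Let $\breve F$ be the completed maximal unramified extension, $\sigma$ its Frobenius, $\mathcal I$ a $\sigma$-stable Iwahori subgroup and $\widetilde W$ the extended affine Weyl group. To $x=w\varepsilon^\mu\in\widetilde W$ and $b\in G(\breve F)$ one attaches the affine Deligne–Lusztig variety
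$$X_x(b)=\{g\in G(\breve F)/\mathcal I\mid g^{-1}b\sigma(g)\in\mathcal Ix\mathcal I\}.$$
If it is nonempty, define $D(x,b)$ by
$$\dim X_x(b)=\tfrac12\bigl(\ell(x)+D(x,b)-\langle\nu(b),2\rho\rangle-\operatorname{def}(b)\bigr).$$
Let $C(x,b)$ be the number of orbits of top dimensional irreducible components under the $\sigma$-centralizer of $b$. The basic problem is to decide nonemptiness and to compute $D$ and $C$.

For $x$ in a shrunken Weyl chamber, He determined nonemptiness and $D$ when $[b]$ is basic [He14], and when $\nu(b)$ lies well below $\mu^{\rm dom}$ [He21]. Schremmer [S2, Theorem 1.3] treated all $[b]$, assuming that $\mu$ is $\mathsf h$-regular for the Coxeter number $\mathsf h$. He conjectured that being shrunken suffices. Our first result is this conjecture.

**Theorem 1.1** (Cf. Theorem 6.1). *Let $x=w\varepsilon^\mu$ be shrunken, i.e. $\operatorname{LP}(x)=\{v\}$, and let $\kappa(b)=\kappa(x)$. Let $E$ be either of the multisets*
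$$E_1=\{e\mid(\omega,e)\in\operatorname{wts}(v\Rightarrow\sigma(wv)),\ v^{-1}\mu-\omega\equiv\lambda(b)\},$$
$$E_2=\{e\mid(\omega,e)\in\operatorname{wts}(v\Rightarrow\sigma(wv)),\ \operatorname{conv}(v^{-1}\mu-\omega)=\nu(b)\}.$$
*Then $X_x(b)\ne\emptyset$ if and only if $E\neq\emptyset$. In this case $D(x,b)=\max E$, and $C(x,b)$ is at most the multiplicity of $\max E$ in $E$.*

The hypothesis on $x$ cannot be dropped, by the $\mathrm{GL}_4$ example in the last section of [S2].

Less was known about $C$. For $x=w_0\varepsilon^\mu$ with $\mu$ dominant, it is given by the Chen–Zhu conjecture, proved by Nie [Ni22] and Zhou–Zhu [ZZ20]. Schremmer [S1, S2] computed it when the regularity of $\mu$ is large compared with $\mu^{\rm dom}-\nu(b)$. In that range and for split $G$, Sadhukhan [Sa26] recently expressed it by weight multiplicities of Demazure modules. We compute it for all shrunken $x$ and all $[b]$.

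Let $\hat G$ be the simply connected complex group with root system $\Phi^\vee$, let $\mathcal B$ be its flag variety and put $\hat S=\hat T^\sigma$. Let $Y_w$ be the Bott–Samelson resolution of the Lusztig variety of those $B\in\mathcal B$ for which $B$ and $g\sigma(B)$ are in relative position $\le w$. Here $g\in\hat S$ is general.

**Theorem 1.2** (Cf. Theorem 6.1). *If $x=w\varepsilon^\mu$ satisfies $\operatorname{LP}(x)=\{1\}$ and $X_x(b)\ne\emptyset$, then*
$$C(x,b)=\dim H^0(Y_w,\mathcal L_\mu)_{\lambda(b)}.$$
*For an arbitrary shrunken $x$, the number $C(x,b)$ is an explicit sum of such weight multiplicities.*

For $w=w_0$ this is the numerical Chen–Zhu conjecture, which we use as an input. Our last result is the second conjecture of [S2], proved for split groups in [S1].

**Theorem 1.3** (Cf. Section 6.2). *Let $x=w\varepsilon^\mu$ be arbitrary and $\operatorname{def}(b)=0$. For $u\in W$ and $v\in\operatorname{LP}(x)$ put*
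$$E(u,v)=\{e\mid(\omega,e)\in\operatorname{wts}(u\Rightarrow\sigma(wu)\dashrightarrow\sigma(wv)),\ u^{-1}\mu-\omega\equiv\lambda(b)\}.$$
*Put $d_0=\max_u\min_v\max E(u,v)$, where $\max\emptyset=-\infty$. If $X_x(b)\neq\emptyset$, then $0\le D(x,b)\le d_0$. If moreover $D(x,b)=d_0$, then $C(x,b)\le\sum_u\min_v(\text{multiplicity of }d_0\text{ in }E(u,v))$.*

As in [He21, S2], we factor $x$ and interchange the factors in the cocenter of the Iwahori–Hecke algebra. Regularity was needed there to make all resulting terms dominant. We use instead that a shrunken element contains $w_0$ as a factor, as in Shi's description of the lowest two-sided cell [Sh87]. This leads to products $T_wT_{\varepsilon^\mu}T_u$ with $\mu$ dominant, on which both sides of Theorem 1.1 can be evaluated.

Section 3 relates the double Bruhat graph to intertwining operators. Section 4 evaluates the above products. For leading coefficients it adapts Clozel's formula for compact traces [Cl90], an approach taken in the spherical case in [ZZ20]. Section 5 treats Lusztig varieties, and Section 6 proves the theorems.

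## 2. Notation

We follow the conventions of [S2]. Write $\widetilde W=W\ltimes\Lambda$, with roots $\Phi$, simple roots $\Delta$ and simple affine roots $\Delta_{\rm af}$. The symbol $\Phi^+(\cdot)$ is the indicator function of the positive roots. For $x=w\varepsilon^\mu$ put
$$\ell(x,\alpha)=\langle\mu,\alpha\rangle+\Phi^+(\alpha)-\Phi^+(w\alpha),\qquad \operatorname{LP}(x)=\{v\in W\mid\ell(x,v\alpha)\geq0\ \ \forall\alpha\in\Phi^+\}.$$
For $v\in\operatorname{LP}(x)$ we have
$$\ell(x)=\langle v^{-1}\mu,2\rho\rangle-\ell(v)+\ell(wv).\tag{2.1}$$
For $L\subseteq\Delta$ we use the usual notation $\Phi_L,W_L,W^L,w_L,\rho_L$. The group $\widetilde W_L=W_L\ltimes\Lambda$ has its own length function $\ell_L$. We write $\mathbb NL^\vee$ for the monoid generated by the coroots of $L$. For dominant $\mu$, let $w_\mu$ be the longest element of its stabilizer. The Newton point $\nu_x$ is defined by $(x\sigma)^N=\varepsilon^{N\nu_x}$ for divisible $N$, and $x$ is *straight* if $\ell(x)=\langle\nu_x^{\rm dom},2\rho\rangle$.

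A bar denotes projection to the coinvariants $\Lambda_\sigma$, and $\operatorname{avg}$ is the $\sigma$-average. We write $\operatorname{conv}(\xi)$ for the least dominant vector $\geq\operatorname{avg}\xi$. The invariant $\lambda(b)\in\Lambda_\sigma$ is the largest element lifting $\kappa(b)$ with average $\le\nu(b)$. We have $\operatorname{conv}\lambda(b)=\nu(b)$ and $\operatorname{def}(b)=\langle\nu(b)-\lambda(b),2\rho\rangle$; see [HV18, §2] and [S0, §3].

The Iwahori–Hecke algebra $\mathcal H$ has the $\mathbb Z[Q]$-basis $\{T_x\}$, with $T_s^2=QT_s+1$. Let $\mathcal H^+$ be the $\mathbb N[Q]$-span of this basis. We write $\equiv$ for congruence modulo all $hh'-h'\sigma(h)$. A *trace* is a linear map vanishing on these elements.

An element is in *standard form* if it is $ux_0$, where $x_0$ is straight, $u$ lies in a finite parabolic subgroup $W_K$ with $K\subseteq\Delta_{\rm af}$, and $x_0\sigma(K)=K$. Then $\ell(ux_0)=\ell(u)+\ell(x_0)$, and all elements of $W_Kx_0$ have the same Newton point.

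**Theorem 2.1** ([HN14], [He14], [He16, Theorem 2.19]).

(a) *Every $T_x$ is congruent to an $\mathbb N[Q]$-combination of basis elements in standard form.*

(b) *There is a trace $F_b$ whose value on a standard form $T_{ux_0}$ is $Q^{\ell(u)+\operatorname{def}(b)}$ if $x_0\in[b]$, and $0$ otherwise. We have $X_x(b)\neq\emptyset$ if and only if $F_b(T_x)\neq0$. In that case $F_b(T_x)$ has degree $D(x,b)$ and leading coefficient $C(x,b)$.*

Our theorems are trivial unless $\kappa(x)=\kappa(b)$. In that case neither $F_b(T_x)$ nor the differences $u^{-1}\mu-\lambda(b)$ change if $\Lambda$ is replaced by the coweight lattice of $\Phi$ (cf. [He14, §6]). So we assume that $G$ is unramified and adjoint. Then $\Lambda_\sigma$ is the character lattice of the torus $\hat S$.

**Theorem 2.2.** *Let $\mu$ be dominant and $w\in W$, with $\sigma$-support $I$.*

(a) *We have $F_b(T_{w\varepsilon^\mu})\ne0$ if and only if $\bar\mu-\lambda(b)\in\mathbb NI^\vee$. The degree is then $\ell(w)$.*

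(b) *For $w=w_0$, the leading coefficient is then the dimension of the $\lambda(b)$-weight space of $\hat S$ in the irreducible $\hat G$-module $V_\mu$.*

Part (a) combines [He21, Theorem 4.2], [MV20, Theorem 1.1] and [Vi21, Theorem 1.1], as explained in the proof of the dimension formula in [S2]. Part (b) is [Ni22, ZZ20] together with [HZZ24, Proposition 2.4.10].

For $p,q\in\mathbb N[Q]$ write $p\preceq q$ if $\deg p\le\deg q$ and, in case of equality, the leading coefficient of $p$ is at most that of $q$. This relation is preserved by $\mathbb N[Q]$-linear combinations. Square brackets extract coefficients.

## 3. Double Bruhat graph

The double Bruhat graph [NW17] has an edge $u\to us_\beta$ for all $u\in W$ and $\beta\in\Phi^+$. In a path, each edge carries an integer $m\ge\Phi^+(-u\beta)$, and the weight of the path is $\sum m\beta^\vee$.

Given $u,u',u''\in W$, choose a reflection order that begins with the set $\{\beta>0\mid u''^{-1}u'\beta>0\}$. Then $\operatorname{wts}(u\Rightarrow u'\dashrightarrow u'')$ is the multiset of pairs (weight, length) of the increasing paths from $u$ to $u'$ that use only roots in this set. It is independent of the order [S1]. We omit $u''$ if it equals $u'$.

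Let $\theta^\mu\in\mathcal H$ be the Bernstein elements, so $\theta^\mu=T_{\varepsilon^\mu}$ for dominant $\mu$. For $s=s_\alpha$ simple,
$$\theta^\mu T_s-T_s\theta^{s\mu}=Q\,\frac{\theta^\mu-\theta^{s\mu}}{1-\theta^{-\alpha^\vee}}.\tag{3.1}$$
Put $Q=t-t^{-1}$, and let $\mathbb K$ be the field of rational functions in $t$ and the $\theta^\mu$. By [Lu89], $\mathcal H$ embeds into $\mathbb K\rtimes W$ via
$$T_s=\frac{Q}{1-\theta^{-\alpha^\vee}}+\iota_s,\qquad \iota_s=\frac{t^{-1}-t\theta^{-\alpha^\vee}}{1-\theta^{-\alpha^\vee}}\,s.\tag{3.2}$$
The $\iota_s$ satisfy the braid relations, which defines $\iota_\pi$ for $\pi\in W$. The $T_y$ with $y\in W$ form a right $\mathbb K$-basis, and $[T_y]h$ refers to this basis. We regard
$$R(u\Rightarrow u'\dashrightarrow u'')=\sum_{(\omega,e)\in\operatorname{wts}(u\Rightarrow u'\dashrightarrow u'')}Q^e\theta^{-\omega}$$
both as a series and as an element of $\mathbb K$.

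**Lemma 3.1.** *For $a,u,\pi\in W$, we have $[T_{uw_0}](T_a\iota_\pi)=w_0R(u\Rightarrow a\pi w_0\dashrightarrow a)$.*

*Proof.* By (3.2),
$$T_y\iota_s=T_{ys}+T_y\,\frac{Q\theta^{\Phi^+(y\alpha)\alpha^\vee}}{1-\theta^{\alpha^\vee}}.$$
Let $\pi=s_1\cdots s_n$ be reduced, with simple roots $\alpha_i$. Put $\beta_i=-w_0s_n\cdots s_{i+1}\alpha_i$. Then $\beta_n,\dots,\beta_1$ begins a reflection order and lists the set $\{\beta>0\mid\pi w_0\beta>0\}$.

Expanding $T_a\iota_\pi$ gives one term for each sequence with $y_0=a$ and $y_i\in\{y_{i-1}s_i,y_{i-1}\}$. Put $u_i=y_is_{i+1}\cdots s_nw_0$. If $y_i=y_{i-1}s_i$, then $u_{i-1}=u_i$. Otherwise $u_{i-1}=u_is_{\beta_i}$ and $u_i\beta_i=-y_i\alpha_i$. The factor produced by such a step, moved to the far right, is
$$w_0\Bigl(\frac{Q\theta^{-\Phi^+(-u_i\beta_i)\beta_i^\vee}}{1-\theta^{-\beta_i^\vee}}\Bigr).$$
Thus the terms enumerate the increasing paths from $u_n=y_nw_0$ to $u_0=a\pi w_0$. ∎

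Let $\mathbf c(h)\in\mathbb K$ be the coefficient of $1\in W$ in $h\in\mathbb K\rtimes W$. The map $\mathbf c$ is $\mathbb K$-linear on both sides. It is invariant under the anti-involution that fixes all $T_s$ and $\theta^\mu$, because this anti-involution sends $\iota_\pi$ to $\iota_{\pi^{-1}}$.

**Corollary 3.2.** *For $v,v'\in W$, we have $\mathbf c(T_v^{-1}T_{v'})=R(v\Rightarrow v')$.*

*Proof.* Since $\iota_\pi\iota_{w_0}\in\mathbb K\iota_{\pi w_0}$, we have $w_0\mathbf c(h)=[T_{w_0}](h\iota_{w_0})$. The symmetrizing form of the finite Hecke algebra gives
$$[T_{w_0}](T_v^{-1}T_y)=[T_1](T_{w_0v^{-1}}T_y)=\delta_{y,vw_0}.$$
Now apply Lemma 3.1 with $a=v'$ and $\pi=w_0$. ∎

From now on, $\mathbf c(h)$ is expanded as a series in the $\theta^{-\alpha^\vee}$, $\alpha\in\Delta$.

## 4. Iwahori–Hecke algebra

The constructions of Sections 4.1–4.3, as well as Lemma 4.5, also apply with $\Delta$ replaced by a $\sigma$-stable subset.

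### 4.1. Positivity

**Lemma 4.1.** *If $x=w\varepsilon^\mu$ and $v\in\operatorname{LP}(x)$, then $T_x=T_{wv}\theta^{v^{-1}\mu}T_v^{-1}$.*

*Proof.* For very dominant $\eta$, the product $x\cdot v\varepsilon^\eta$ is length additive by (2.1). Hence $T_xT_v\theta^\eta=T_{wv}\theta^{v^{-1}\mu+\eta}$. ∎

For $L\subseteq\Delta$, the $T_y\theta^\xi$ with $y\in W_L$ span a subalgebra $\mathcal H_L$. It is the Iwahori–Hecke algebra of $\widetilde W_L$, with standard basis $\{T^L_m\}$.

For $g=ym$ with $y\in W^L$ and $m=w\varepsilon^\xi\in\widetilde W_L$, put $P_g=T_yT^L_m$. These elements form a basis of $\mathcal H$. Let $\eta$ be orthogonal to $L$ and large on $\Delta\setminus L$. An element of $W_L$ that is length positive for $m$ in $\widetilde W_L$ lies in $\operatorname{LP}(g\varepsilon^\eta)$. So Lemma 4.1 and (2.1) give
$$P_g\theta^\eta=T_{g\varepsilon^\eta},\qquad\ell(g\varepsilon^\eta)=\ell(y)+\ell_L(m)+\langle\xi+\eta,2\rho-2\rho_L\rangle.\tag{4.1}$$
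Let $N_L$ consist of the negative affine roots with gradient in $\Phi_L$ and of all affine roots with gradient in $\Phi^-\setminus\Phi_L$. By (4.1), we have $T_\tau P_g=P_{\tau g}$ if $\ell(\tau)=0$, and for $a\in\Delta_{\rm af}$,
$$T_{r_a}P_g=\begin{cases}P_{r_ag}+QP_g,&a\in gN_L,\\P_{r_ag},&\text{otherwise.}\end{cases}\tag{4.2}$$
In particular, $T_xP_g$ is an $\mathbb N[Q]$-combination of the $P_{x'g}$ with $x'\le x$.

Give $Q^eT_y\theta^\xi$ the *Bernstein degree* $e+\ell(y)$. By (3.1), this defines an algebra filtration. By (3.2), the $Q$-degree of $\mathbf c(h)$ is at most the Bernstein degree of $h$.

### 4.2. Blocks

Let $\mathcal Z$ be the set of those $z$ that are of maximal length in $zW$. Equivalently, $\operatorname{LP}(z)=\{1\}$. Equivalently again, $z=w\varepsilon^\mu$ with $\mu$ dominant, and $w$ has a reduced word ending in one for $w_\mu$.

**Definition 4.2.** A *block* is a product $h=T_zT_u=T_w\theta^\mu T_u$ with $z=w\varepsilon^\mu\in\mathcal Z$ and $u\in W$. Put $k(h)=\ell(w)+\ell(u)$ and $\mu(h)=\mu$. Let $I(h)$ be the union of the $\sigma$-supports of $w$ and $u$. We say that $h$ *reaches* $[b]$ if $\bar\mu-\lambda(b)\in\mathbb NI(h)^\vee$.

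If $y=y'u$ with $y'$ minimal in $yW$, then $T_yT_{w_0}=T_{y'w_0}T_{w_0uw_0}$. So the blocks are exactly the products $T_yT_{w_0}$ with $y\in\widetilde W$. They form a basis of $\mathcal H$, and their $\mathbb N[Q]$-span is $\mathcal H^+T_{w_0}$.

We record two facts about a block $h$, with $I=I(h)$ and $k=k(h)$. First, $\langle\mu,\gamma\rangle>0$ for $\gamma\in\Delta\setminus I$, because $w_\mu\in W_I$. Every $y\notin W_I$ satisfies $y\mu\le s_\gamma\mu$ for some such $\gamma$. Hence
$$\langle y\mu,2\rho-2\rho_I\rangle<\langle\mu,2\rho-2\rho_I\rangle\qquad(y\in W\setminus W_I).\tag{4.3}$$
Second, let $w^*$ be the Demazure product of $\sigma^{-1}(u)$ and $w$. Then $w^*\varepsilon^\mu\in\mathcal Z$, the $\sigma$-support of $w^*$ is $I$, and
$$h\equiv T_{\sigma^{-1}(u)}T_w\theta^\mu=Q^{k-\ell(w^*)}T_{w^*\varepsilon^\mu}+\sum Q^eT_{y\varepsilon^\mu}.\tag{4.4}$$
All terms of the last sum have $y\in W_I$ and $e+\ell(y)<k$.

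**Proposition 4.3.** *Let $h=T_w\theta^\mu T_u$ be a block, and let $I_0$ be the union of the supports of $w$ and $u$.*

(a) *The coefficient $[\theta^\xi]\mathbf c(h)$ lies in $\mathbb N[Q]$. It has degree $k(h)$ if $\mu-\xi\in\mathbb NI_0^\vee$, and vanishes otherwise.*

(b) *The value $F_b(h)$ lies in $\mathbb N[Q]$. It has degree $k(h)$ if $h$ reaches $[b]$, and vanishes otherwise.*

*Proof.* Part (b) follows from (4.4) and Theorem 2.2(a).

For (a), allow any dominant $\mu$ and any $w,u\in W$. By (3.1) and (4.2), $h$ is an $\mathbb N[Q]$-combination of elements $T_y\theta^\xi$ with $y\in W_{I_0}$ and $\mu-\xi\in\mathbb NI_0^\vee$. Its Bernstein degree is at most $\ell(w)+\ell(u)$. Corollary 3.2, applied in $\mathcal H_{I_0}$, gives the positivity, the vanishing and the upper bound on the degree.

For the lower bound, put $\mathbf c_{w,u}=[Q^{\ell(w)+\ell(u)}]\mathbf c(T_w\theta^\mu T_u)$. We have $T_w=\sum_{v\le w}\widetilde R_{v,w}T_{v^{-1}}^{-1}$, where the $R$-polynomial $\widetilde R_{v,w}$ is monic of degree $\ell(w)-\ell(v)$ in $Q$. Thus
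$$\mathbf c_{w,u}=\sum_{v\le w}[Q^{\ell(v)+\ell(u)}]\,\mathbf c(T_{v^{-1}}^{-1}\theta^\mu T_u).$$
Each summand has non-negative coefficients, by (4.2) and Corollary 3.2. So $\mathbf c_{w,u}$ increases coefficientwise with $w$ in the Bruhat order. By the anti-involution, it also increases with $u$.

Choose $w'\le w$ and $u'\le u$ such that every simple reflection of $I_0$ occurs exactly once in the concatenation of their reduced words. No nonempty subword of this word has product $1$. Hence (3.2) gives $\mathbf c_{w',u'}=\theta^\mu\prod_{\alpha\in I_0}(1-\theta^{-\alpha^\vee})^{-1}$. ∎

### 4.3. Restriction maps

Let $L\subseteq\Delta$ be $\sigma$-stable. For $y\in W^L$ write $hT_y=\sum_{y'\in W^L}T_{y'}A_{y',y}(h)$ with $A_{y',y}(h)\in\mathcal H_L$. Define
$$r_L(h)=\sum_{y\in W^L}A_{y,\sigma(y)}(h),\qquad\operatorname{tr}(h)=\overline{r_\emptyset(h)}\in\mathbb Z[Q][\Lambda_\sigma].$$
We write $r^I_L$ for the analogous map on $\mathcal H_I$. Such maps and their Mackey formula are studied in [CH17].

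**Lemma 4.4.**

(a) *If $\phi$ is a trace on $\mathcal H_L$, then $\phi\circ r_L$ is a trace. We have $r_L=r_L^I\circ r_I$ for $L\subseteq I$.*

(b) *We have $r_L(\mathcal H^+)\subseteq\mathcal H_L^+$. If $h$ is a block, then $r_L(h)$ is a sum of terms $Q^eB$, where $B$ is a block of $\mathcal H_L$ and $e+k(B)\le k(h)$.*

(c) *If $I$ is $\sigma$-stable and $h\in\mathcal H_I$, then $r_L(h)=\sum_d d^{-1}\bigl(r^I_{I\cap dL}(h)\bigr)$. Here $d$ runs over the $\sigma$-fixed minimal representatives of $W_I\backslash W/W_L$, and $d^{-1}(T_y\theta^\xi)=T_{d^{-1}yd}\theta^{d^{-1}\xi}$.*

(d) *Write $h=\sum h_yy$ in $\mathbb K\rtimes W$. Then $\operatorname{tr}(h)=\sum_{y\in W}\overline{y(h_{y^{-1}\sigma(y)})}$. In particular, $\operatorname{tr}(h)$ is $W^\sigma$-invariant.*

*Proof.* (a) The matrix $A(h)$ is multiplicative in $h$ and $\sigma$-equivariant. Transitivity follows from $W^L=W^I\cdot W_I^L$.

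(b) The first claim follows from (4.2). Since $T_{w_0}T_y=T_{w_0yw_0}T_{w_0}\in\mathcal H^+T_{w_L}$, it also follows that $r_L(h)\in\mathcal H_L^+T_{w_L}$. The map $r_L$ does not raise the Bernstein degree. Each $B$ has non-negative coefficients in the basis $T_y\theta^\xi$, and has Bernstein degree exactly $k(B)$ by Proposition 4.3(a). This gives the inequality.

(c) Filter $\mathcal H$ by the sums of the bimodules $\mathcal H_IT_d\mathcal H_L$ with $\ell(d)\le n$. By (3.1), we have $h'T_d=T_d\,d^{-1}(h')$ modulo lower terms for $h'\in\mathcal H_{I\cap dL}$. So the graded piece indexed by $d$ is $\mathcal H_I\otimes_{\mathcal H_{I\cap dL}}\mathcal H_L$. Only the pieces fixed by $\sigma$ contribute to $r_L$.

(d) Compute the twisted trace in the basis $\{y\}$ instead of $\{T_y\}$. The base change is $\sigma$-equivariant. It remains defined and invertible after projection to $\Lambda_\sigma$, since no coroot projects to zero. ∎

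Let $h=T_w\theta^\mu T_u$ be a block. Concatenate reduced words for $w$ and $u$ to a word $s_1\cdots s_k$ with simple roots $\alpha_i$. Put $j=\ell(w)$, and arrange that $s_{l+1}\cdots s_j$ is a word for $w_\mu$.

A *closed gallery* is a sequence $y_0,\dots,y_k\in W$ with $y_i\in\{y_{i-1},y_{i-1}s_i\}$ and $y_k=\sigma(y_0)$. As $t\to\infty$, the element $T_s/Q$ tends to $(1+s)(1-\theta^{-\alpha^\vee})^{-1}$. So (d) gives
$$[Q^k]\operatorname{tr}(h)=\sum_{\text{closed galleries}}\frac{\theta^{y_j\mu}}{\prod_{i=1}^k(1-\theta^{-y_i\alpha_i^\vee})},\tag{4.5}$$
with exponents in $\Lambda_\sigma$. The terms with $y_0=1$ add up to $[Q^k]\overline{\mathbf c(h)}$.

### 4.4. A trace dominating the class polynomial

The next lemma is a form of [HN15, Theorem B].

**Lemma 4.5.** *Let $x=ux_0$ be in standard form, let $L$ be $\sigma$-stable and let $y\in W^L$. Assume that $\tau=y^{-1}x_0\sigma(y)$ lies in $\widetilde W_L$, and that $\nu_\tau$ is dominant and orthogonal to $L$.*

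(a) *We have $\ell_L(\tau)=0$ and $T_{x_0}T_{\sigma(y)}=T_yT^L_\tau$.*

(b) *One can always choose $(L,y)$ such that $L$ contains all simple roots orthogonal to $\nu_\tau$. Then $y^{-1}W_Ky$ is a standard parabolic subgroup of $\widetilde W_L$, and $T_x\equiv T^L_{y^{-1}uy\tau}$.*

*Proof.* (a) By (4.1), the element $x_0\cdot\sigma(y)\varepsilon^\eta=y\tau\varepsilon^\eta$ has length $\ell_L(\tau)+\ell(x_0)+\ell(\sigma(y)\varepsilon^\eta)$. So $\ell_L(\tau)=0$, and the product is length additive.

(b) Take $y$ minimal with $y^{-1}\nu_{x_0}$ dominant. Since $x_0\sigma$ permutes $K$, the gradients of $K$ are orthogonal to $\nu_{x_0}$. Hence $y^{-1}r_ay\in\widetilde W_L$ for $a\in K$. By (4.1), its length is $\ell(r_ay\varepsilon^\eta)-\ell(y\varepsilon^\eta)$, which must be $1$. So $T_{r_a}T_y=T_yT^L_{y^{-1}r_ay}$. Finally, $T_x\equiv T_y^{-1}T_xT_{\sigma(y)}$. ∎

Fix $[b]$, and write $\nu=\nu(b)$ and $\lambda=\lambda(b)$. We have $\nu-\operatorname{avg}\lambda=\sum_of_o\operatorname{avg}\alpha_o^\vee$ with $0\le f_o<1$, where $o$ runs over the $\sigma$-orbits in $\Delta$ and $\alpha_o\in o$. Let $J$ be the union of the orbits with $f_o>0$. Then $\operatorname{def}(b)=2\sum f_o$. Since $\nu=\operatorname{conv}\lambda$, the vector $\nu$ is orthogonal to $J$.

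For $o\subseteq J$, let $\varpi_o$ be the sum of the fundamental weights of $\Phi_J$ indexed by $o$. Then $\varpi_o(\lambda)=-f_o$ and $\sum_o\varpi_o=\rho_J$. Call $\xi\in\Lambda$, and likewise $w\varepsilon^\xi\in\widetilde W_J$, *relevant* if $\bar\xi\in\lambda+\mathbb Z\Phi_J^\vee$. Relevant elements with $\ell_J=0$ exist, and they have Newton point $\nu$.

Such an element $\tau$ is not $\sigma$-conjugate in $\widetilde W_J$ to any $w\varepsilon^\xi\in\widetilde W_L$ with $L\subsetneq J$ $\sigma$-stable. Otherwise $\varpi_o(\xi)=\varpi_o(\nu)=0$ for $o\subseteq J\setminus L$, whereas $\varpi_o(\xi)\in-f_o+\mathbb Z$.

It follows that $\tau\sigma$ has *only one fixed point* in the apartment of $\Phi_J$, namely the barycenter of the base alcove. Indeed, a nonzero vector fixed by the linear part of $\tau\sigma$ could be made dominant, and its stabilizer would give such an $L$.

The algebra $\mathcal H_J$ has the $\sigma$-invariant character $\chi(T_y\theta^\xi)=t^{\ell(y)+\langle\xi,2\rho_J\rangle}$. For $\sigma$-stable $L\subseteq J$, define $\psi_L$ on $\mathcal H_L$ by
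$$\psi_L(T_y\theta^\xi)=\begin{cases}\chi(T_y\theta^\xi),&\xi\text{ relevant and }\varpi_o(\xi)>0\text{ for all }o\subseteq J\setminus L,\\0,&\text{otherwise.}\end{cases}$$
This is a trace, because $\mathcal H_L$ is graded by $(\Lambda/\mathbb Z\Phi_L^\vee)_\sigma$. Put
$$\psi=\sum_{L\subseteq J}(-1)^{\#((J\setminus L)/\sigma)}\,\psi_L\circ r^J_L,\qquad\Psi_b=Q^{\operatorname{def}(b)}\,\psi\circ r_J.$$

**Lemma 4.6.** *Let $m\in\widetilde W_J$ be in standard form. Then $\psi(T^J_m)=1$ if $m$ is relevant and $\ell_J(m)=0$. Otherwise $\psi(T^J_m)=0$.*

*Proof.* We may assume that $m$ is relevant. Apply Lemma 4.5(b) in $\widetilde W_J$. It gives $T^J_m\equiv h:=T^I_{u'\tau}$, where $I\subseteq J$ is the set of simple roots orthogonal to the $J$-dominant vector $\nu'=\nu_\tau$.

Suppose that $I=J$. Then $K=\emptyset$, since otherwise the barycenter of the face of type $K$ would be a second fixed point of $\tau\sigma$. So $m=\tau$. For $L\ne J$ we have $r_L^J(T^J_\tau)=0$, because a nonzero term would $\sigma$-conjugate $\tau$ into $\widetilde W_L$. Hence $\psi(T_m^J)=\chi(T^J_\tau)=1$.

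Now let $I\neq J$. By (4.2), every basis element occurring in some $r^I_{I'}(h)$ is indexed by a $\sigma$-conjugate under $W_I$ of an element of $y^{-1}W_Ky\,\tau$. So its index has Newton point $\nu'$.

Expand $\psi(h)$ by Lemma 4.4(c), and group the terms by the pair $(d,I')$ with $I'=I\cap dL$. Put $\zeta=d^{-1}\nu'$ and $J_+=\{\alpha\in J\mid\langle\zeta,\alpha\rangle>0\}$. The sets $L$ in this group are the unions of $d^{-1}I'$ with an arbitrary $\sigma$-stable subset of $J_+$. Such an $L$ contributes $\pm\chi(d^{-1}r^I_{I'}h)$ if $\varpi_o(\zeta)>0$ for all $o\subseteq J\setminus L$, and contributes $0$ otherwise.

The alternating sum over the group therefore vanishes unless both of the following hold:

- $\varpi_o(\zeta)\le0$ on the orbits where $\langle\zeta,\alpha\rangle>0$;
- $\varpi_o(\zeta)>0$ on the orbits where $\langle\zeta,\alpha\rangle<0$.

Let $\zeta_J=\sum n_\alpha\alpha^\vee$ be the projection of the $\sigma$-invariant vector $\zeta$ to $\mathbb R\Phi_J^\vee$. For an invariant inner product, the two conditions give $(\zeta_J,\zeta_J)=\sum n_\alpha(\zeta_J,\alpha^\vee)\le0$. This contradicts $I\ne J$. ∎

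**Proposition 4.7.** *For all $x\in\widetilde W$, we have $\Psi_b(T_x)\in\mathbb N[Q]$ and $F_b(T_x)\preceq\Psi_b(T_x)$.*

*Proof.* Positivity follows from Lemmas 4.4(b) and 4.6 and Theorem 2.1(a). For the inequality we may assume that $x=ux_0$ is in standard form with $x_0\in[b]$. It suffices to find a term $Q^{\ell(u)}T^J_{\tau'}$ in $r_J(T_x)$, with $\tau'$ relevant of length zero.

Let $\tau$ be relevant with $\ell_J(\tau)=0$, and let $I\supseteq J$ be the set of simple roots orthogonal to $\nu$. No root outside $\Phi_J$ vanishes on $(\Phi_J^\perp)^\sigma$. So $\tau\sigma$ fixes a point in the apartment of $\Phi_I$ that lies on no wall. Hence $\tau$ is $\sigma$-conjugate in $\widetilde W_I$ to an element with $\ell_I=0$.

By Lemma 4.5, $x_0$ is also $\sigma$-conjugate to an element with $\ell_I=0$ and Newton point $\nu$. These two elements have the same Newton and Kottwitz points. So they have the same image in $(\Lambda/\mathbb Z\Phi_I^\vee)_\sigma$, and are $\sigma$-conjugate. Thus $x_0=g\tau\sigma(g)^{-1}$ for some $g\in\widetilde W$.

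The set $N_J$ is stable under $\tau\sigma$. So $gN_J$ cuts out an $x_0\sigma$-stable positive system in the finite root system spanned by $K$. The unique element of $W_K$ that makes this system standard commutes with $x_0\sigma$. Multiplying $g$ by it, we may assume that $K\subseteq gN_J$.

Write $g=ym$ with $y\in W^J$ and $m\in\widetilde W_J$, and put $\tau'=m\tau\sigma(m)^{-1}$. By Lemma 4.5(a), we have $\ell_J(\tau')=0$ and $T_xT_{\sigma(y)}=T_uP_{y\tau'}$. The element $m$ maps the unique fixed point of $\tau\sigma$ to that of $\tau'\sigma$, so $\ell_J(m)=0$. Hence $K\subseteq gN_J=y\tau'N_J$. By (4.2), $T_uP_{y\tau'}$ contains the term $Q^{\ell(u)}P_{y\tau'}$. ∎

### 4.5. Leading coefficients

In this subsection, "order" means order of vanishing at $t=0$. Thus $Q$ has order $-1$.

**Lemma 4.8.** *Let $h$ be a block, put $I=I(h)$ and $k=k(h)$, and let $\alpha\in I$ be fixed by $\sigma$. Then the expansion of $r^I_{\{\alpha\}}(h)$ in blocks has no term $Q^k\theta^\xi$ with $\langle\xi,\alpha\rangle=1$.*

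*Proof.* Define a $\sigma$-invariant character $\phi$ of $\mathcal H_{\{\alpha\}}$ by
$$\phi(T_{s_\alpha})=t,\qquad\phi(\theta^\xi)=t^{\langle\xi,\alpha\rangle}2^{\langle\xi,2\rho-\alpha\rangle}.$$
A term $Q^eB$ as in Lemma 4.4(b) has a value of order $-e+k(B)+\langle\mu(B),\alpha\rangle$. This is at least $2-k$, except for the terms in the statement. Those have order $1-k$, and their initial coefficients all have the same sign. So it suffices to show that $\phi(r^I_{\{\alpha\}}h)$ has order at least $2-k$.

By (3.2), $\mathcal H_I$ acts on functions $f:W_I\to\mathbb C(t)$ via $(\theta^\xi f)(y)=\phi(\theta^{y^{-1}\xi})f(y)$ and
$$(T_{s_\gamma}f)(y)=\frac{Q}{1-p^{-1}}f(y)+\frac{t^{-1}-tp^{-1}}{1-p^{-1}}f(s_\gamma y),\qquad p=\phi(\theta^{y^{-1}\gamma^\vee}).$$
Put $n=\langle\gamma^\vee,y\alpha\rangle$ and $n^+=\min(2,\max(n,0))$. Both coefficients have order at least $n^+-1$. The second vanishes exactly when $y\alpha=\gamma$. So the functions on $\{y\mid y\alpha>0\}$ form a quotient module.

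In this quotient, the delta function $\delta_1$ is a $\phi$-eigenvector, and the $T_y\delta_1$ with $y\alpha>0$ form a basis by triangularity. Hence $\phi(r^I_{\{\alpha\}}h)$ is the trace of $h\sigma$ on the quotient.

Compute this trace in the basis of delta functions, using the word $s_1\cdots s_k$ of Section 4.3. Each term gives positive roots $\beta_0,\dots,\beta_k\in\Phi_I$ with $\beta_i\in\{\beta_{i-1},s_i\beta_{i-1}\}$ and $\beta_k=\sigma(\beta_0)$. Put $n_i=\langle\alpha_i^\vee,\beta_{i-1}\rangle$. The term has order at least $N-k$, where
$$N=\langle\mu,\beta_j\rangle+\sum_in_i^+.$$
Suppose that $N\le1$.

First consider the case $\langle\mu,\beta_j\rangle=0$. Then $\beta_l,\dots,\beta_j$ are orthogonal to $\mu$. The root $s_j\cdots s_{i+1}\beta_i$ is negative for $i=l$ and positive for $i=j$. It changes only at steps with $\beta_i=\beta_{i-1}$, and then by $n_i$ times a positive root. So some such step has $n_i>0$.

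In either case, $N\le 1$ therefore leaves no room for a step that lowers the height of $\beta_i$. Since $\beta_k=\sigma(\beta_0)$, all $\beta_i$ are equal to one $\sigma$-fixed root $\beta$. Every $\sigma$-orbit in $I$ occurs in the word, so some $n_i$ is positive. It follows that $\langle\mu,\beta\rangle=0$, that exactly one $n_i$ is positive, and that this $n_i$ equals $1$.

Put $\gamma=\alpha_i$ for this $i$. Every simple root orthogonal to $\mu$ occurs in the word for $w_\mu$. So $\langle\beta^\vee,\beta\rangle=2$ forces $\gamma^\vee$ to have coefficient at least $2$ in $\beta^\vee$. Moreover, $s_\gamma$ occurs exactly once in the word for $w_\mu$. For the fundamental weight $\varpi_\gamma$, the latter fact shows that $\gamma$ has coefficient $1$ in $\varpi_\gamma-w_\mu\varpi_\gamma$. But $\varpi_\gamma-w_\mu\varpi_\gamma\ge\varpi_\gamma-s_\beta\varpi_\gamma\ge2\beta$. This is a contradiction. ∎

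**Proposition 4.9.** *Let $h$ be a block and $k=k(h)$. Then $\deg\Psi_b(h)\le k$. If $h$ reaches $[b]$, then $[Q^k]\Psi_b(h)=[Q^k\theta^\lambda]\operatorname{tr}(h)$.*

*Proof.* Let $Q^eB$ be a term of $r_L(h)$ with $\psi_L(B)\neq0$, and put $\xi=\mu(B)$. Then $\varpi_o(\xi)>0$ for $o\subseteq J\setminus L$. Since $\xi$ is dominant for $L$, this implies $\varpi_o(\xi)\ge0$ for all $o\subseteq J$. As $\xi$ is relevant, we get $\varpi_o(\xi)\ge1-f_o$.

Equality holds for all $o$ exactly when $\bar\xi=w_J\lambda$, because the numbers $\varpi_o(w_J\lambda)$ lie in $(0,1)$. Also $\langle w_J\lambda,2\rho_J\rangle=\operatorname{def}(b)$. So $\psi_L(Q^eB)$ has order
$$-e+k(B)+\langle\xi,2\rho_J\rangle\ \ge\ \operatorname{def}(b)-k.$$
Equality holds exactly for the terms $Q^k\theta^\xi$ with $\bar\xi=w_J\lambda$. This proves the degree bound.

Suppose that $h$ reaches $[b]$, and put $I=I(h)$. Then $\operatorname{avg}\lambda\le\nu\le\operatorname{avg}\mu(h)$, so $J\subseteq I$. In Lemma 4.4(c), the summand indexed by $d\ne1$ involves only exponents in the convex hull of $d^{-1}W_I\mu(h)$. By (4.3), these are not relevant. So the terms giving equality all occur in $r^I_L(h)$.

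Consider such a term with $L\neq\emptyset$, and let $\alpha\in o\subseteq L$. Since $\theta^\xi$ is a block of $\mathcal H_L$, we have
$$1\le\langle\operatorname{avg}\xi,\alpha\rangle\le2(1-f_o)/\#o.$$
Thus $\sigma\alpha=\alpha$ and $\langle\xi,\alpha\rangle=1$. By transitivity and positivity, $r^I_{\{\alpha\}}(h)$ then contains $Q^k\theta^\xi$. This contradicts Lemma 4.8.

So only $L=\emptyset$ contributes, and $[Q^k]\Psi_b(h)=\pm[Q^k\theta^{w_J\lambda}]\operatorname{tr}(h)$. Both coefficients are non-negative, so they are equal. We conclude by Lemma 4.4(d). ∎

**Theorem 4.10.** *If a block $h$ reaches $[b]$, then the leading coefficient of $F_b(h)$ is $[Q^{k(h)}\theta^{\lambda(b)}]\operatorname{tr}(h)$.*

*Proof.* By (4.4), we may assume that $h=T_z$ with $z=w\varepsilon^\mu\in\mathcal Z$. Put $k=\ell(w)$ and $n=\ell(w_0)$. The element $\mathbf e=\sum_{u\in W}t^{\ell(u)-n}T_u$ satisfies $T_s\mathbf e=\mathbf eT_s=t\mathbf e$. Hence
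$$\sum_{u\in W}t^{-\ell(u)}T_{zu}=t^{-n}T_w\theta^\mu\mathbf e\equiv t^{k-2n}T_{w_0}\theta^\mu\mathbf e=\sum_{u\in W}t^{k+\ell(u)-3n}\,T_{w_0}\theta^\mu T_u.$$
Apply $F_b$ or $\Psi_b$. By Propositions 4.3 and 4.9, the right side has degree at most $k$ in $t$, and only $u=w_0$ contributes to $t^k$.

For $F_b$, the coefficient of $t^k$ is $\dim(V_\mu)_\lambda$, by (4.4) and Theorem 2.2. For $\Psi_b$, it is $[Q^n\theta^\lambda]\operatorname{tr}(T_{w_0}\theta^\mu)$, by Proposition 4.9 and (4.4). The leading term of $T_{w_0}$ is the Demazure operator $\sum_{y\in W}y\cdot\prod_{\alpha>0}(1-\theta^{-\alpha^\vee})^{-1}$. So Lemma 4.4(d) and Weyl's character formula again give $\dim(V_\mu)_\lambda$.

On the left side, Proposition 4.7 shows that each summand has degree at most $k$. It also shows that its $t^k$-coefficient for $F_b$ is at most that for $\Psi_b$. The totals agree, so equality holds for each $u$. Take $u=1$ and apply Proposition 4.9. ∎

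## 5. Lusztig varieties

Let $\sigma$ act on $\hat G$ by a pinned automorphism. Write $\mathcal B=\hat G/\hat B$, with $\hat B$ the negative Borel subgroup. Then $\mathcal L_\mu$ is globally generated for dominant $\mu$, and its fibre at $y\hat B$ has weight $y\mu$.

Let $h$ be a block with word $s_1\cdots s_k$ as in Section 4.3. Let $Z\subseteq\mathcal B^{k+1}$ be the smooth variety of tuples $(B_0,\dots,B_k)$ such that $B_{i-1}$ and $B_i$ are equal or in relative position $s_i$. Denote the projections by $p_i$. The conditions $B_{i-1}=B_i$ define a simple normal crossing divisor $\partial Z$. For general $g\in\hat S$ put
$$Y_h=\{B_\bullet\in Z\mid B_k=g\sigma(B_0)\},\qquad\mathcal L_h=p_j^*\mathcal L_\mu.$$
For $h=T_{w\varepsilon^\mu}$, this is the pair $(Y_w,\mathcal L_\mu)$ of the introduction. For untwisted Lusztig varieties, vanishing theorems of the following kind are due to Brosnan–Hong–Lee [BHL25].

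**Proposition 5.1.** *We have $\operatorname{ch}H^0(Y_h,\mathcal L_h)=[Q^k]\operatorname{tr}(h)$ as characters of $\hat S$. If $h$ reaches $[b]$, then*
$$\dim H^0(Y_h,\mathcal L_h)_{\lambda(b)}\le[Q^k\theta^{\lambda(b)}]\overline{\mathbf c(h)}.$$

*Proof.* Write $Y=Y_h$. The total space of the family obtained by letting $g$ vary in $\hat G$ is smooth over $Z$, and the $\sigma$-conjugates of $\hat S$ are dense in $\hat G$. By generic smoothness, $Y$ is smooth of dimension $k$, with normal bundle $p_k^*T_{\mathcal B}$ and simple normal crossing boundary $\partial Y=Y\cap\partial Z$. The usual formula for Bott–Samelson varieties reads
$$\omega_Z=\mathcal O(-\partial Z)\otimes p_0^*\mathcal L_{-\rho^\vee}\otimes p_k^*\mathcal L_{-\rho^\vee}.$$
Since $\sigma\rho^\vee=\rho^\vee$, adjunction gives $\omega_Y=\mathcal O(-\partial Y)$.

*Vanishing.* For $n\ge0$ put $\mathcal L^{(n)}=\mathcal L_h\otimes p_0^*\mathcal L_{n\rho^\vee}$. It is pulled back from a very ample bundle along a map $f$. The target of $f$ is $\hat G/\hat P_\mu$ if $n=0$, and $\hat G/\hat P_\mu\times\mathcal B$ otherwise.

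The restriction of $f$ to $Y\setminus\partial Y$ is affine. Indeed, $Z\setminus\partial Z$ is an iterated $\mathbb A^1$-bundle over the variety of pairs $(B_l,B_j)$ in relative position $w_\mu$. The latter is a bundle over $\hat G/\hat P_\mu$ with affine fibre, namely the Levi factor of $\hat P_\mu$ modulo $\hat T$.

Let $H$ be the pullback of a general member of twice the very ample system. Then $Y\setminus(\partial Y\cup H)$ is affine, $\partial Y+H$ has simple normal crossings, and $\mathcal L^{(n)}\sim_{\mathbb Q}K_Y+\partial Y+\frac12H$.

We now use the injectivity theorem of Ambro and Fujino [Fu, Theorem 1.4]. Let $\mathcal L\sim_{\mathbb Q}K_Y+\Gamma$ on a smooth proper variety, where $\Gamma$ has simple normal crossing support and coefficients in $(0,1]$. The theorem says that $H^q(Y,\mathcal L)\to H^q(Y,\mathcal L(\Gamma'))$ is injective for every effective $\Gamma'$ supported on $\Gamma$. In the limit, $H^q(Y,\mathcal L^{(n)})$ injects into the cohomology of an affine open set. So it vanishes for $q>0$.

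*Characters.* The $\hat S$-fixed points of $Y$ are the closed galleries. At such a point, $T_{y_0}\mathcal B$ cancels against the normal space, so the tangent weights are the $y_i\alpha_i^\vee$. The Atiyah–Bott formula gives
$$\theta^{-n\rho^\vee}\operatorname{ch}H^0(Y,\mathcal L^{(n)})=\sum_{\text{closed galleries}}\frac{\theta^{n(y_0\rho^\vee-\rho^\vee)+y_j\mu}}{\prod_i(1-\theta^{-y_i\alpha_i^\vee})}.$$
For $n=0$ this is (4.5). For large $n$, only galleries with $y_0=1$ contribute to the coefficient of $\theta^{\lambda(b)}$. That coefficient is therefore $[Q^k\theta^{\lambda(b)}]\overline{\mathbf c(h)}$.

*The inequality.* Let $\varsigma$ be the highest weight section of $\mathcal L_{\rho^\vee}$. It remains to show that multiplication by $p_0^*\varsigma^n$ is injective on sections of weight $\lambda(b)$.

Let $Y'$ be a connected, hence irreducible, component of $Y$. By Białynicki-Birula, it contains a fixed point at which all $y_i\alpha_i$ are positive. There $\ell(y_i)\le\ell(y_{i-1})$ for all $i$. Since the gallery is closed, it is constant, equal to some $\sigma$-fixed $y\in W^{I(h)}$.

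Sections of $\mathcal L_h$ on $Y'$ embed into the completed stalk at this point, so their weights are $\le y\mu$. If $y\neq1$, then (4.3) excludes the weight $\lambda(b)$. If $y=1$, then $p_0^*\varsigma$ is not identically zero on $Y'$. ∎

## 6. Affine Deligne–Lusztig varieties

### 6.1. Shrunken elements

Let $x=w\varepsilon^\mu$ with $\operatorname{LP}(x)=\{v\}$. As in [S2], define $\mu_v$ by $\langle\mu_v,\alpha\rangle=\Phi^+(-v\alpha)$ for $\alpha\in\Delta$, and put
$$x_1=wv\,\varepsilon^{v^{-1}\mu-\mu_v},\qquad x_2=\varepsilon^{\mu_v}v^{-1}.$$
Then $v\in\operatorname{LP}(x_2)$. For simple $\alpha$ we have $\ell(x_1,\alpha)=\ell(x,v\alpha)$. This number is positive, since otherwise $vs_\alpha\in\operatorname{LP}(x)$. So $x_1\in\mathcal Z$.

By Lemma 4.1, $T_x=T_{x_1}T_{x_2}\equiv T_{x_2}T_{\sigma(x_1)}$. The last product lies in $\mathcal H^+T_{w_0}$. We can therefore define a finite multiset $M(x)$, consisting of pairs of a block and an integer, by
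$$T_{x_2}T_{\sigma(x_1)}=\sum_{(h,e)\in M(x)}Q^eh.$$

**Theorem 6.1.** *Let $x$ be shrunken and $\kappa(x)=\kappa(b)$. Let $M(x,b)\subseteq M(x)$ consist of the pairs whose block reaches $[b]$. Then $X_x(b)$, $M(x,b)$, $E_1$ and $E_2$ are either all empty or all nonempty. In the latter case,*
$$D(x,b)=\max_{(h,e)\in M(x,b)}(e+k(h))=\max E_1=\max E_2$$
*and*
$$C(x,b)=\sum_{\substack{(h,e)\in M(x,b)\\ e+k(h)=D(x,b)}}\dim H^0(Y_h,\mathcal L_h)_{\lambda(b)}.$$
*This number is at most the multiplicity of $D(x,b)$ in $E_1$, and hence in $E_2$.*

*Proof.* We have $T_{x_2}T_{\sigma(x_1)}=\theta^{\mu_v}T_v^{-1}T_{\sigma(wv)}\theta^{\sigma(v^{-1}\mu-\mu_v)}$. Applying $F_b$ and $\mathbf c$, and using Corollary 3.2, we obtain
$$F_b(T_x)=\sum_{M(x)}Q^eF_b(h),\qquad\overline{\theta^{v^{-1}\mu}R(v\Rightarrow\sigma(wv))}=\sum_{M(x)}Q^e\,\overline{\mathbf c(h)}.$$
The $\theta^{\lambda(b)}$-coefficient of the second expression is $\sum_{e\in E_1}Q^e$. By Proposition 4.3, there is no cancellation. In both $F_b(T_x)$ and this coefficient, a pair $(h,e)$ contributes a polynomial of degree $e+k(h)$ if $h$ reaches $[b]$, and zero otherwise. With Theorem 2.1, this proves the claims on nonemptiness and dimension for $E_1$.

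We have $E_1\subseteq E_2$. Conversely, suppose that $\theta^\xi$ occurs in $\mathbf c(h)$ and that $\operatorname{conv}\xi=\nu(b)$. Then $\mu(h)-\xi\in\mathbb NI(h)^\vee$. Since $\mu(h)$ is dominant, $\operatorname{avg}\xi\le\nu(b)\le\operatorname{avg}\mu(h)$. Hence $\bar\xi\le\lambda(b)\le\overline{\mu(h)}$, so $h$ reaches $[b]$. Thus every element of $E_2$ is bounded by an element of $E_1$.

The formula for $C(x,b)$ follows from Theorem 4.10 and the first part of Proposition 5.1. The bound follows from the second part. ∎

This proves Theorem 1.1. If $\operatorname{LP}(x)=\{1\}$, then $M(x)$ consists of the single pair $(T_{\sigma(x)},0)$. Applying $\sigma^{-1}$ does not change $\operatorname{tr}$, so Theorem 1.2 follows as well.

**Remark 6.2.** The Demazure module formula of [Sa26] does not persist without its regularity assumption. Let $G=\mathrm{PGL}_3$ and $x=s_1s_2\varepsilon^{\mu}$ with $\mu=3\varpi_1^\vee$. Then $x\in\mathcal Z$ and $X_x(1)\neq\emptyset$. But the Demazure module of $s_1s_2$ in $V_\mu$ has no zero weight.

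### 6.2. Classes of defect zero

*Proof of Theorem 1.3.* Here $J=\emptyset$. So Proposition 4.7 and Lemma 4.4(d) give
$$F_b(T_x)\preceq[\theta^{w_0\lambda(b)}]\operatorname{tr}(T_x)=\sum_{y\in W}p_y,\qquad p_y=[\theta^{w_0\lambda(b)}]\,\overline{[T_y](T_xT_{\sigma(y)})}.$$
Fix $y\in W$ and $v\in\operatorname{LP}(x)$. Put $\pi=v^{-1}\sigma(y)$ and $u=\sigma(y)w_0$. In this proof, expand in positive powers of the $\theta^{\alpha^\vee}$.

By Lemma 3.1, $T_v\iota_\pi-T_{\sigma(y)}$ has non-negative coefficients. Left multiplication by $T_x$ preserves this property, by (4.2). Lemma 4.1 gives $T_xT_v\iota_\pi=T_{wv}\iota_\pi\theta^{\sigma(y)^{-1}\mu}$. Using Lemma 3.1 once more, we obtain the coefficientwise inequality
$$[T_y](T_xT_{\sigma(y)})\le w_0\Bigl(\theta^{u^{-1}\mu}R(\sigma^{-1}(u)\Rightarrow wu\dashrightarrow wv)\Bigr).$$
Applying $\sigma$ to a path does not change its weight in $\Lambda_\sigma$. Hence $p_y\le\sum_{e\in E(u,v)}Q^e$ coefficientwise, for every $v\in\operatorname{LP}(x)$. As $y$ runs over $W$, so does $u$. The theorem now follows from Theorem 2.1(b). ∎

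## 7. Outlook

Outside the shrunken chambers we prove only the upper bounds of Theorem 1.3 and Proposition 4.7. There $T_x$ need not be congruent to a positive combination of blocks, and we have no closed formula for $D(x,b)$.

Inside the shrunken chambers, Theorem 1.2 is an equality of numbers. It would be interesting to find a basis of $H^0(Y_w,\mathcal L_\mu)$ indexed by irreducible components, extending Nie's parametrization for $w=w_0$.
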